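\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Dehn}{Dehn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}

\title{A quantitative Curtis-Tits-Phan theorem for Kac-Moody groups and arithmetic groups}
\author{Claude}
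\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Dehn function of the Curtis-Tits presentation of an infinite, irreducible, $2$-spherical Kac-Moody group over a finite field.
It is quadratic if the diagram is affine and exponential otherwise.
The exponential bounds come from measuring how far two chambers of the twin building are from being opposite.
The affine case is part of a theorem on lattices acting on Euclidean buildings.
This theorem also shows that an $\cS$-arithmetic group of total rank $d$ over a global function field is undistorted up to dimension $d-1$, and has quadratic Dehn function if $d\ge 3$.
This proves the distortion conjecture of Bux and Wortman, in its homological form, in positive characteristic.
\end{abstract}

\section{Introduction}

A recognition theorem identifies a group from a few of its subgroups and their intersections.
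The Curtis-Tits theorem does this for groups of Lie type, using the Levi subgroups of rank at most $2$.
Abramenko and M\"uhlherr~\cite{AM} extended it to $2$-spherical Kac-Moody groups.
Over a finite field the result is a finite presentation of an infinite group.
In this paper we determine how efficient that presentation is.

We recall the geometric method, for which see~\cite{BGHS,Gr}.
A Kac-Moody group acts on a twin building $(\Delta_+,\Delta_-)$, and the pairs of opposite chambers form the \emph{opposites geometry} $\Gamma$.
One proves that $\Gamma$ is simply connected, and Tits' lemma turns this into an amalgam presentation.
Restricting to the pairs $(c,c^\sigma)$ for a suitable involution $\sigma$ gives the Phan-type theorems.

This method shows that every cycle is null-homotopic, but it does not count the elementary homotopies that are needed.
That count is the Dehn function of the group.
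In the product $\Delta_+\times\Delta_-$ a cycle of length $n$ bounds a disc of area $O(n^2)$, but such a disc can run far away from $\Gamma$.

Blok and Hoffman~\cite{BH} found an amalgam for the symplectic group by admitting chambers that are only almost opposite.
They also pointed to the role of such pairs in non-spherical twin buildings.
Here we admit all pairs of chambers and regard the length of their codistance as a height above $\Gamma$.
In affine type a disc can be moved at random so that only an exponentially small part of it lies at a given large height.
In every other type some cycles surround a high point, and avoiding that point has an exponential cost.

There are two reasons to ask for these Dehn functions.
First, for large fields the non-affine groups are simple modulo their finite centres~\cite{CR1}, and they form one of the main families of finitely presented infinite simple groups.
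Caprace and R\'emy~\cite{CR2} proved that their word metric is undistorted in $\Delta_+\times\Delta_-$, and their finiteness properties are studied in~\cite{AG,Ma}.
We know of no earlier computation of the Dehn function of any of them.
Other finitely presented simple groups with at least exponential Dehn function were constructed by Zaremsky~\cite{Za}.

Second, the affine case belongs to a problem on arithmetic groups that goes back to Thurston and Gromov.
Bux and Wortman~\cite{BW} conjectured that an $\cS$-arithmetic group of total rank $d$ is undistorted up to dimension $d-1$.
Dimension $1$ is the theorem of Lubotzky, Mozes and Raghunathan~\cite{LMR}.
Young~\cite{Y1} proved that $\SL_n(\ZZ)$ has quadratic Dehn function for $n\ge5$, and Leuzinger and Young~\cite{LY} settled the conjecture for lattices in real Lie groups.
Over function fields, the finiteness properties were determined in~\cite{BW,BKW}.
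Polynomial bounds in dimensions below $|\cS|$ are due to Bestvina, Eskin and Wortman~\cite{BEW}, and groups of global rank one were treated by Young~\cite{Y2}.
These results give no bound for the Dehn function of $\SL_n(\FF_q[t])$.

\paragraph{The main results}
Let $A=(a_{st})_{s,t\in S}$ be an indecomposable generalized Cartan matrix with infinite Weyl group $W$.
Assume that $A$ is \emph{$2$-spherical}, that is, $a_{st}a_{ts}\le 3$ for $s\ne t$.
Let $G=G_A(q)$ be the split, simply connected, minimal Kac-Moody group over $\FF_q$.
The Curtis-Tits theorem of~\cite{AM} holds under the following condition, which is empty if $q\ge4$.
\begin{itemize}
\item[(co)] There is no subdiagram $B_2$ if $q=2$, and no subdiagram $G_2$ if $q\le3$.
\end{itemize}

\begin{thm}\label{thm:KM}
\begin{itemize}
\item[\rm(a)] If $W$ is affine, then $G$ is finitely presented and its Dehn function is quadratic.
\item[\rm(b)] If $W$ is not affine and {\rm(co)} holds, then the Dehn function of $G$ is exponential.
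\end{itemize}
\end{thm}

Now let $K$ be a global function field, $\cS$ a finite non-empty set of places, and $\bG$ a simply connected, absolutely almost simple $K$-group.
Then $\Lambda=\bG(\cO_\cS)$ acts on the product $X$ of the Bruhat-Tits buildings of the groups $\bG(K_v)$, $v\in\cS$.
The dimension of $X$ is the \emph{total rank} $d=\sum_{v\in\cS}\operatorname{rank}_{K_v}\bG$.

Subdivide $X$ barycentrically and fix an orbit of $\Lambda$.
Let $X(R)$ be the subcomplex spanned by the vertices at distance at most $R$ from this orbit.
Write $\|c\|$ for the $\ell^1$-norm of an integral simplicial chain.
We call $\Lambda$ \emph{undistorted up to dimension $m$} if for every $R$ there are $R'$ and $C$ with the following property.
For $1\le k\le m$ and every $k$-chain $c$ of $X$ with boundary in $X(R)$, there is a $k$-chain of $X(R')$ with the same boundary and with norm at most $C\|c\|$.

\begin{thm}\label{thm:arith}
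The group $\bG(\cO_\cS)$ is undistorted up to dimension $d-1$.
If $d\ge3$, then its Dehn function is quadratic.
\end{thm}

If $\bG$ is $K$-isotropic, then $d-1$ cannot be replaced by $d$.
Otherwise Brown's criterion would show that $\bG(\cO_\cS)$ is of type $FP_d$, contrary to~\cite{BW}.

\begin{cor}
For every $q$, the groups $\SL_n(\FF_q[t])$ with $n\ge4$, $\Sp_{2n}(\FF_q[t])$ with $n\ge3$, and $\Sp_4(\FF_q[t,t^{-1}])$ have quadratic Dehn function.
So does the Kac-Moody group $E_9(q)$, whereas $E_n(q)$ has exponential Dehn function for all $n\ge10$.
\end{cor}

The proof of Theorem~\ref{thm:arith} follows the strategy of Leuzinger and Young~\cite{LY}: one constructs random fillings from the building at infinity, bounds an exponential moment of their height, and iterates.
The covers that we use come from~\cite{LS,Y2}.
What we add is a moment estimate for orbits of compact open subgroups, and a way of randomizing that keeps these symmetries.
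The lower bound in Theorem~\ref{thm:KM}(b) integrates a small area form, as the argument for $\SL_3(\ZZ)$ in~\cite[Ch.~10]{Ep} does.
The upper bound makes the reduction to rank $2$ relations in~\cite{AM} effective.

\paragraph{Organization of this paper}
Section~\ref{sec:prelim} collects the known results that we use.
In Section~\ref{sec:cycle} we construct cycles of exponential area in the opposites geometry.
In Section~\ref{sec:amalgam} we prove the matching upper bound.
Section~\ref{sec:action} treats the action of a lattice on a Euclidean building.
In Section~\ref{sec:random} we construct the random fillings.
In Section~\ref{sec:final} we bring them down to bounded height and prove Theorems~\ref{thm:KM} and~\ref{thm:arith}.

\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes a positive constant whose value may change from line to line.
A quantity is \emph{bounded} if it is at most such a constant.

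\subsection{Cycles and presentations}
A cycle in a graph \emph{decomposes} into cycles $\omega_1,\dots,\omega_j$ if, up to inserting and deleting returns, it is a product of conjugates of $\omega_1^{\pm1},\dots,\omega_j^{\pm1}$.
A map that sends vertices to vertices and edges to paths preserves decompositions.

In a finitely presented group, a \emph{relation} is a word representing $1$, or equivalently a cycle in the Cayley graph.
Its \emph{area} is the least number of defining relators into which it decomposes.
The largest area of a relation of length at most $n$ is $\Dehn(n)$.
As usual, $f\preceq g$ means $f(n)\le Cg(Cn)+Cn$, and Dehn functions are taken up to the resulting equivalence.
They do not depend on the presentation, and do not change on dividing by a finite normal subgroup.
A finitely presented group that is not hyperbolic satisfies $\Dehn(n)\succeq n^2$ (see~\cite[III.H.2]{BrH}).

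\begin{lem}\label{lem:boot}
Let $f\colon[1,\infty)\to[1,\infty)$ be non-decreasing.
If $f(t)\le t^Cf(C\log t)$ for all large $t$, then $f$ is bounded by a polynomial.
\end{lem}
\begin{proof}
Choose $t_0$ such that for $t\ge t_0$ the hypothesis holds, $1\le C\log t\le t/2$, and $(C\log t)^{C+1}\le t$.
Induction gives $f(t)\le f(t_0)t^{C+1}$.
\end{proof}

\subsection{Kac-Moody groups and twin buildings}
We write $\ell$ for the length and $\le$ for the Bruhat order of a Coxeter system $(W,S)$.
The following map is studied in~\cite{BFL}.

\begin{lem}\label{lem:parabolic}
For $J\subseteq S$ there is a map $m\colon W\to W_J$, equal to the identity on $W_J$, such that
\begin{itemize}
\item[\rm(a)] $m(vs)\in\{m(v),m(v)s\}$ for $v\in W$ and $s\in S$;
\item[\rm(b)] if $u\in W_J$ and $u\le v$, then $u\le m(v)$.
\end{itemize}
\end{lem}
\begin{proof}
The Demazure product, given by $v*s=\max(v,vs)$, makes $W$ a monoid.
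It is presented by the braid relations and $s*s=s$.
Hence sending $S-J$ to $1$ defines a homomorphism $m$ onto $(W_J,*)$.
This gives (a).
Part (b) holds because the Demazure product of a word dominates the product of each subword.
\end{proof}

For the next three facts see~\cite{Ti} and~\cite[Chs.~5, 8]{AB}.
Let $\Phi$ be the set of real roots of $A$, with simple roots $\alpha_s$.
The group $G$ has root groups $U_\alpha$ of order $q$, a finite torus $T$, and a subgroup $N$ with $N/T=W$ that permutes the root groups.
Put $G_J=\langle T,U_{\pm\alpha_s}\mid s\in J\rangle$ and $\Phi_w=\{\alpha>0\mid w^{-1}\alpha<0\}$.
The twin building has Weyl distance $\delta$, codistance $\delta^*$, standard opposite chambers $c_\pm$, and panels of size $q+1$.
\begin{itemize}
\item[(K1)] If $\delta^*(x,y)=w$, then $\delta^*(\cdot,y)$ takes the values $w$ and $sw$ on the $s$-panel of $x$.
The longer value is taken exactly once.
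The same holds for the $s$-panel of $y$, with $w$ and $ws$.
\item[(K2)] The group $G$ is transitive on the pairs in $\Delta_+\times\Delta_-$ of codistance $w$.
The stabilizer of $p_w=(c_+,wc_-)$ is $U_wT$, where $U_w=\prod_{\alpha\in\Phi_w}U_\alpha$.
Expressions in this product are unique when $\Phi_w$ is ordered by a reduced word for $w$.
\item[(K3)] Let $\alpha,\beta\in\Phi_w$ be distinct, $u\in U_\alpha$ and $u'\in U_\beta$.
Then $[u,u']=\prod u_\gamma$, where $1\ne u_\gamma\in U_\gamma$ and the roots $\gamma=i\alpha+j\beta\in\Phi_w$, with $i,j\ge1$, are ordered by $j/i$.
\end{itemize}
The relations in (K3), together with the multiplication tables of the groups $U_\alpha$, $\alpha\in\Phi_w$, are the \emph{Steinberg relations} of $\Phi_w$.
Their structure constants are integers that can be computed over $\mathbb C$.
So $\gamma$ occurs in (K3) only if the complex root space $\mathfrak g_\gamma$ lies in the Lie algebra generated by $\mathfrak g_\alpha$ and $\mathfrak g_\beta$.
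We also need the following results.
\begin{itemize}
\item[(K4)] (Caprace~\cite{Ca}) The nilpotency class of $\mathfrak n_w=\bigoplus_{\alpha\in\Phi_w}\mathfrak g_\alpha$ is at most a constant $\kappa$ that is independent of $w$.
\item[(K5)] (\cite{Ab,AM}) Assume (co).
For $J=\{s,t\}$ the groups $U_{\alpha_s}$ and $U_{\alpha_t}$ generate a group containing all positive root groups of $G_J$, and likewise for negative roots.
Moreover, $G$ is the universal completion of the amalgam $\{G_J\mid |J|\le2\}$.
\end{itemize}

\subsection{Euclidean buildings}
Let $X$ be a product of thick, locally finite buildings of irreducible affine type, with a chamber-transitive group of automorphisms.
Put $d=\dim X$.
We subdivide $X$ barycentrically and scale its CAT(0) metric so that chambers have diameter at most $1$.
The word chamber always refers to the original building.
\begin{itemize}
\item[(X1)] A closed edge path of length $n$ decomposes into at most $Cn^2$ boundaries of triangles.
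A simplicial cycle $z$ of positive dimension bounds a chain of norm at most $C\|z\|^2$ within distance $C\|z\|$ of its support.
Both statements follow by coning off connected components and applying the deformation theorem~\cite[Ch.~10]{Ep}.
\item[(X2)] The boundary $\partial X$ is a spherical building of dimension $d-1$ \cite[Ch.~11]{AB}.
In the cone topology its set of vertices is compact and metrizable, and incidence is a closed relation.
Let $[x,\xi,t]$ be the point at distance $t$ from $x$ on the ray to $\xi\in\partial X$.
If $\angle$ is the Tits angle, then by~\cite[II.9]{BrH}
\[
\dist([x,\xi,t],[x',\xi',t'])\le\dist(x,x')+t\,\angle(\xi,\xi')+|t-t'|.
\]
\item[(X3)] (Lang and Schlichenmaier~\cite{LS}) For every $r>0$, the space $X$ has a cover by sets of diameter at most $Cr$ such that a set of diameter at most $r$ meets at most $d+1$ members.
\end{itemize}

\section{A cycle in the opposites geometry}\label{sec:cycle}

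In this section $W$ is not affine.
Choose $J\subseteq S$ minimal such that $W_J$ is irreducible and neither finite nor affine.
Then $|J|\ge3$, and all components of proper subdiagrams of $J$ are spherical or affine.
So $W_J$ is generated by the reflections in the facets of a simplex of finite volume in the hyperbolic space $\HH=\HH^{|J|-1}$ (see~\cite[6.8]{Hu}).
Fix an interior point $o$ of this simplex and put $\|u\|=\dist(o,uo)$ for $u\in W_J$.
Let $m$ be the map of Lemma~\ref{lem:parabolic}.

\begin{lem}\label{lem:far}
Suppose that $\delta^*(a,b)=w\in W_J$.
Then every pair $(x,y)$ of opposite chambers satisfies
\[
\|m(\delta(a,x))\|+\|m(\delta(b,y))\|\ge\|w\|.
\]
\end{lem}
\begin{proof}
If $r$ is a reflection and $u<ru$, then $o$ and $uo$ lie on the same side of the wall of $r$, and so $\|u\|\le\|ru\|$.
Thus $\|\cdot\|$ is monotone for the Bruhat order.

Move from $x$ to $a$ and from $y$ to $b$ along minimal galleries.
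By (K1), $w$ is the product of a subword of a reduced word for $\delta(a,x)$ followed by one for $\delta(y,b)$.
By the deletion condition we may take this subword to be reduced.
Its letters then lie in $J$.
Hence $w=uv^{-1}$ with $u,v\in W_J$, $u\le\delta(a,x)$ and $v\le\delta(b,y)$.
Now use $\|w\|\le\|u\|+\|v\|$ and Lemma~\ref{lem:parabolic}(b).
\end{proof}

Fix $s\in J$.
The lattice $W_J$ contains a loxodromic element with no fixed point on the boundary of the wall of $s$.
A high power of it moves this wall to an ultraparallel wall.
Let $t\colon\HH\to\RR$ be the nearest point projection onto the common perpendicular of the two walls, parametrized by arc length.
We arrange that the wall of $s$ is $t^{-1}(0)$ and that $t(o)<0$.
The product $g$ of the two reflections, taken in the right order, satisfies
\[
t(gp)=t(p)+\lambda,\qquad t(sp)=-t(p)\qquad(p\in\HH)
\]
for some $\lambda>0$.
Let $\bar t=\max(-1,\min(1,t))$.
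At distance $r$ from the perpendicular, the gradient of $t$ has norm $1/\cosh r$.
Since $\bar t$ is locally constant where $|t|>1$, we get
\begin{equation}\label{eq:gradient}
|\nabla\bar t\,(p)|\le Ce^{-\dist(o,p)}.
\end{equation}

\begin{prop}\label{prop:lower}
If $G$ is finitely presented, then $\Dehn(n)\succeq e^n$.
\end{prop}
\begin{proof}
Let $n$ be large and put $w=g^ns$.
Then $t(wp)=t(w^{-1}p)=n\lambda-t(p)$.
The wall $t=0$ and its image $t=n\lambda$ under $w$ are distinct, and both separate $o$ from $wo$.
Hence $w$ has a reduced word $s_1\cdots s_l$ with $s_1=s_l=s$.
Here $l\le Cn$.
Put $w_i=s_1\cdots s_i$ and $t_i=t(w_io)$.

\emph{The cycle.}
Take chambers $a\in\Delta_+$ and $b\in\Delta_-$ with $\delta^*(a,b)=w$.
By thickness there are galleries
\[
\begin{array}{lll}
a=x_0^\pm,x_1^\pm,\dots,x_l^\pm&\text{of type }s_1,\dots,s_l&\text{with }x_1^+\ne x_1^-,\\[2pt]
b=y_l^\pm,y_{l-1}^\pm,\dots,y_0^\pm&\text{of type }s_l,\dots,s_1&\text{with }y_{l-1}^+\ne y_{l-1}^-.
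\end{array}
\]
By (K1) we have $\delta^*(x_i^\epsilon,y_j^\eta)=s_{i+1}\cdots s_j$ for $i\le j$ and all signs $\epsilon,\eta$.
In particular each \emph{arc} $(x_i^\epsilon,y_i^\eta)_{0\le i\le l}$ consists of opposite pairs.
Traverse the arcs with signs $(+,+)$, $(+,-)$, $(-,-)$, $(-,+)$ in this order, alternately forwards and backwards.
This gives a cycle in $\Gamma$.
Write each of its pairs as $kp_1$ with $k\in G$.
By (K2) and local finiteness, consecutive elements $k$ are at bounded distance in the Cayley graph.
Joining them by shortest paths gives a relation $\omega$ of length at most $Cn$.

\emph{An area form.}
Define maps from $\Delta_+$ and $\Delta_-$ to $\HH$ by
\[
P(x)=m(\delta(x_1^-,x))\,o,\qquad Q(y)=m(\delta(y_{l-1}^-,y))\,o.
\]
By Lemma~\ref{lem:parabolic}(a) they send adjacent chambers to points at bounded distance.
For $k\in G$ put
\[
\Theta(k)=\bigl(\bar t(P(kc_+)),\ \bar t(Q(kc_-))\bigr)\in[-1,1]^2.
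\]
To a cycle $k_0,\dots,k_j=k_0$ of the Cayley graph we assign the signed area $\frac12\sum\det(\Theta(k_i),\Theta(k_{i+1}))$ of its image polygon.
This number is additive under decomposition.

Consider a defining relator through $k$.
By~\eqref{eq:gradient} its polygon lies in a rectangle with sides at most $Ce^{-\dist(o,P(kc_+))}$ and $Ce^{-\dist(o,Q(kc_-))}$.
We have $\delta^*(x_1^-,y_{l-1}^-)=sws$ and $\|sws\|\ge n\lambda-C$.
So by Lemma~\ref{lem:far} the signed area of the relator has absolute value at most $Ce^{-n\lambda}$.

\emph{The signed area of $\omega$.}
For $i\ge1$, the Weyl distances from $x_1^-$ to $x_i^+$ and $x_i^-$ are $w_i$ and $sw_i$.
For $i\le l-1$, those from $y_{l-1}^-$ to $y_i^+$ and $y_i^-$ are $w^{-1}w_i$ and $sw^{-1}w_i$.
Therefore
\[
t(P(x_i^\epsilon))=\epsilon t_i,\qquad t(Q(y_i^\eta))=\eta(n\lambda-t_i),
\]
up to a bounded error when $i=0$ or $i=l$.
One of $t_i$ and $n\lambda-t_i$ is at least $n\lambda/2$.
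Thus, for large $n$, every edge of the polygon that comes from the arc $(\epsilon,\eta)$ lies in the side $\{\epsilon\}\times[-1,1]$ or in the side $[-1,1]\times\{\eta\}$.
The end $i=0$ of the arc lies in the second of these sides, and the end $i=l$ lies in the first.
So the polygon stays on the boundary of the square and winds once around it.
Its signed area is $\pm4$.
It follows that $\omega$ has area at least $e^{n\lambda}/C$.
\end{proof}

\section{The Curtis-Tits amalgam}\label{sec:amalgam}

In this section we assume (co) and use the finite presentation of (K5).
Its generators are the elements of the groups $G_J$ with $|J|\le2$.
Relations of bounded length have bounded area.

\subsection{Root words}
\begin{defn}
A \emph{root word of depth at most $n$} is a word $\nu u\nu^{-1}$, where $u\in U_{\alpha_s}$ for some $s\in S$, and $\nu$ is a word of length at most $n$ in the generators that lie in $N$.
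\end{defn}
If $\alpha\in\Phi_w$, then each element of $U_\alpha$ is represented by a root word of depth at most $\ell(w)$.

\begin{lem}\label{lem:rootwords}
If two root words of depth at most $n$ represent the same element, then the relation between them has area at most $Cn^2$.
\end{lem}
\begin{proof}
We may assume that the relation is $\nu u\nu^{-1}=u'$ with $1\ne u\in U_{\alpha_s}$ and $u'\in U_{\alpha_t}$.
The image $w\in W$ of $\nu$ satisfies $w\alpha_s=\alpha_t$.
If $w\ne1$, choose $r\in S$ with $wr<w$, so that $r\ne s$.
Write $w=w'v$, where $1\ne v\in W_{\{r,s\}}$ and $w'\alpha_r,w'\alpha_s>0$.
Since $w'(v\alpha_s)$ is simple, $v\alpha_s$ is $\alpha_r$ or $\alpha_s$.

By induction, $\nu$ equals a product of at most $2n+1$ generators in $N$ whose successive conjugations keep $u$ in simple root groups.
Each conjugation is a relation of bounded length.
Replacing $\nu$ by this product costs $Cn^2$, because $N$ is an extension of the CAT(0) group $W$ by a finite normal subgroup.
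\end{proof}

\begin{lem}\label{lem:collect}
There is a polynomial $f$, independent of $w$, such that a relation among $j$ elements of the groups $U_\alpha$, $\alpha\in\Phi_w$, follows from at most $f(j)$ Steinberg relations of $\Phi_w$.
\end{lem}
\begin{proof}
The \emph{level} of $\gamma\in\Phi_w$ is the largest $i$ such that $\mathfrak g_\gamma$ lies in the $i$-th term of the lower central series of $\mathfrak n_w$.
By (K4) it is at most $\kappa$.
The product in (K3) has at most $\kappa^2$ factors, and their levels exceed those of $\alpha$ and $\beta$.

Sort the word by repeatedly interchanging adjacent letters whose roots are in the wrong order, inserting the commutator each time.
Any two letters are interchanged at most once.
If $n_i$ is the total number of letters of level at most $i$ that ever appear, then $n_1\le j$ and $n_{i+1}\le j+\kappa^2n_i^2$.
So the process stops after polynomially many steps.
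Finally multiply together the letters in each root group.
By (K2) the resulting letters are trivial.
\end{proof}

\begin{lem}\label{lem:steinberg}
Let $a(n)$ be the largest area of a Steinberg relation of a set $\Phi_w$ with $\ell(w)\le n$, written in root words of depth at most $n$.
Then $a(n)\le C^n$.
\end{lem}
\begin{proof}
We show that $a(n)\le C(a(n-1)+n^2)$.
By Lemma~\ref{lem:rootwords}, at a cost of $Cn^2$ we may conjugate a Steinberg relation by a generator in $N$ and choose new root words for it.

Let $\ell(w)=n\ge2$, and let $J$ consist of the first two letters of a reduced word for $w$.
Write $w=vw'$ with $v\in W_J$ and $w'$ shortest in $W_Jw$.
Then $\ell(w')\le n-2$ and $\Phi_w=\Phi_v\cup v\Phi_{w'}$.
After conjugating by a representative of $v^{-1}$, each of the roots $\alpha,\beta$ of the given relation is a negative root of $G_J$ or lies in $\Phi_{w'}$.
If both are of the first kind, then the relation can be written with bounded length.
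If both are of the second kind, then induction applies.

So let $\alpha$ be of the first kind and $\beta\in\Phi_{w'}$; the other order is treated in the same way.
The roots $i\alpha+j\beta$ in the commutator are not roots of $G_J$, so they lie in $\Phi_{w'}$.
By (K5), the element $u\in U_\alpha$ is a product of boundedly many elements of the groups $U_{-\alpha_s}$, $s\in J$.
For $s\in J$ we have
\[
\{-\alpha_s\}\cup\Phi_{w'}=s\Phi_{sw'},\qquad \ell(sw')\le n-1.
\]
Hence the conjugate of a root word of $\Phi_{w'}$ by an element of $U_{-\alpha_s}$ can be rewritten as a product of boundedly many root words of $\Phi_{w'}$, at a cost of $a(n-1)+Cn^2$.
Boundedly many such steps remove $u$ and $u^{-1}$ from the relation.
What remains is a relation among boundedly many root words of $\Phi_{w'}$.
By Lemma~\ref{lem:collect} its area is at most $C(a(n-1)+n^2)$.
\end{proof}

\subsection{Almost opposite chambers}
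The product $\Delta_+\times\Delta_-$ is a building of type $W\times W$.
The \emph{height} of its chamber $(x,y)$ is $\ell(\delta^*(x,y))$.
By (K1) each panel has a unique highest chamber.
Let $\cC$ be the graph in which this chamber is joined to the other chambers of the panel.

The Davis realization of a building is CAT(0) \cite[Ch.~12]{AB}.
Therefore a cycle of length $n$ in $\cC$ through $p_1$ decomposes into at most $Cn^2$ cycles of bounded length, each contained in a residue of rank $2$ and having height at most $Cn$.
We call these \emph{small cycles}.

For each chamber $p$ of codistance $w$, choose $g_p\in G$ with $p=g_pp_w$.
Let $p'$ be a lower neighbour of $p$, of codistance $w'$.
If the first coordinate changes, then $w'=sw$, and we let $\nu\in N\cap G_{\{s\}}$ represent $s$.
If the second coordinate changes, we let $\nu=1$.
In both cases a root group in $U_w$ is transitive on the lower chambers of the relevant panel of $p_w$, and $\nu U_{w'}\nu^{-1}\le U_w$.
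Hence $g_p^{-1}g_{p'}\in U_w\nu T$.

We label the edge from $p$ to $p'$ by a word for this element.
The word consists of a \emph{block}, with one root word of depth at most $\ell(w)$ for each root of $\Phi_w$, followed by a generator in $N$.
The reverse edge gets the inverse label.

\begin{lem}\label{lem:small}
The label of a small cycle has area at most $C^n$.
\end{lem}
\begin{proof}
Let the cycle start at $p$ and lie in the residue $R$, and put $R_0=g_p^{-1}R$.
Consider a prefix of the label that does not end inside a block.
Let $g$ be its value, and let $\nu$ be the product of its letters outside the blocks.
We claim that $g\nu^{-1}$ stabilizes $R_0$.
Suppose that this holds just before a block with value in $U_w$.
At one end of the block the prefix carries $p_w$ into $R_0$.
Since $U_w$ fixes $p_w$, this is true at both ends.
Hence $\nu p_w\in R_0$, and so $\nu U_w\nu^{-1}$ stabilizes $R_0$.
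The claim follows by induction.

For $x,y\in W$ let $\Phi(x,y)=x\Phi_{x^{-1}y}$.
Viewing roots as half-apartments, this is the set of roots that contain $x$ and not $y$.
Move the letters outside the blocks to the right end of the word, conjugating the blocks on the way.
We have just seen that each block now has its roots in a set $\Phi(x,y)$ with $(xc_+,yc_-)\in R_0$.
These pairs $(x,y)$ form a product $R_+\times R_-$ of two residues of the Coxeter complex.
Their ranks add up to $2$, and $1\in R_+$.
There are two cases.

(1) No wall crosses both $R_+$ and $R_-$.
Choose $(x,y)\in R_+\times R_-$ at maximal distance.
Every wall that crosses $R_+$ or $R_-$ separates $x$ from $y$.
So $\Phi(x,y)$ contains the roots of all the blocks.
After conjugating by a representative of $x^{-1}$, the relation consists of at most $Cn$ root words of one set $\Phi_w$, followed by a word of bounded length with value in $N$.
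Both parts represent $1$, since $U_w\cap N=1$.

(2) Some wall crosses both.
Then $R_+=\{1,s\}$ and $R_-=\{w,sw\}$, with $sw=wt>w$ for some $t\in S$.
The roots of the blocks lie in $\Phi_w\cup\{\pm\alpha_s\}$, where
\[
\Phi_w\cup\{\alpha_s\}=\Phi_{sw},\qquad\Phi_w\cup\{-\alpha_s\}=s\Phi_{sw}.
\]
Only boundedly many root words belong to $\pm\alpha_s$.
Move them to the right, beginning with the last one.
This uses at most $Cn$ Steinberg relations of $\Phi_{sw}$ or their conjugates.
We obtain at most $Cn$ root words of $\Phi_w$, followed by a word of bounded length with value in $G_{\{s\}}N$.
The group $U_w$ lies in the unipotent radical of the standard positive parabolic subgroup with Levi factor $G_{\{s\}}$.
This parabolic subgroup meets $N$ inside $G_{\{s\}}$.
So again both parts represent $1$.

In both cases $\ell(w)\le Cn$, and Lemmas~\ref{lem:rootwords}, \ref{lem:collect} and~\ref{lem:steinberg} finish the proof.
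\end{proof}

\begin{prop}\label{prop:upper}
If {\rm(co)} holds, then $\Dehn(n)\preceq e^n$.
\end{prop}
\begin{proof}
Let $1=k_0,\dots,k_n=1$ be a cycle in the Cayley graph.
Join the chambers $k_ip_1$ by paths of bounded length in $\cC$.
If $p$ lies on the $i$-th path, then $p$ has bounded height and $g_p$ is at bounded distance from $k_i$.
So the label of the resulting cycle differs from the given relation by $O(n)$ relations of bounded length.
Decompose this cycle into small cycles and apply Lemma~\ref{lem:small}.
\end{proof}

\section{The group action on a Euclidean building}\label{sec:action}

From now on $X$ is a Euclidean building as in Section~\ref{sec:prelim}.
Let $S_1,\dots,S_e$ be the components of its Coxeter diagram.
Let $L$ be a second countable, locally compact group that acts continuously and properly on $X$, preserving types.
We assume that $L$ is transitive on the pairs of chambers at each given Weyl distance.
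Let $\Lambda\le L$ be a lattice.
Fix a chamber $c_0$ with barycentre $o$, and put
\[
O=\Lambda o,\qquad h(x)=\dist(x,O).
\]

Let $\mu$ be the invariant probability measure on $\Lambda\backslash L$.
Under $g\mapsto gc_0$ it gives the $\Lambda$-orbit of a chamber $c$ a mass proportional to $1/|\Lambda_c|$.
Let $\cH$ be the resulting Hilbert space of real $\Lambda$-invariant functions on chambers.
Let $\cH_0$ be the subspace of functions with mean zero.
Averaging over $s$-panels is an orthogonal projection $E_s$ of $\cH$.

\begin{defn}
The lattice $\Lambda$ has a \emph{gap in each factor} if
\begin{equation}\label{eq:gap}
\|f\|^2\le C\sum_{s\in S_i}\|f-E_sf\|^2\qquad\text{for all }f\in\cH_0\text{ and }1\le i\le e.
\end{equation}
\end{defn}

\subsection{The two families of lattices}

\begin{lem}\label{lem:gapKM}
Let $G$ be a Kac-Moody group of affine type, let $X=\Delta_+\times\Delta_-$, and let $L$ be the group of type-preserving automorphisms of $X$.
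Then $G$ acts with finite kernel, and its image in $L$ is a lattice with a gap in each factor.
\end{lem}
\begin{proof}
The group $L$ contains the image of $G\times G$, so it has the required transitivity.
It is generated by compact subgroups and so is unimodular.
By (K2) the orbits of $G$ on chambers are indexed by $W$, and the stabilizers have order $|T|q^{\ell(w)}$.
Since $W$ has polynomial growth, we obtain a lattice, with $\mu(w)$ proportional to $q^{-\ell(w)}$.

By symmetry it suffices to treat the first factor.
For $w\ne1$ choose a \emph{parent} $sw<w$, and put $\nabla f(w)=f(w)-f(sw)$.
By (K1),
\[
\sum_{s\in S_1}\|f-E_sf\|^2\ge\tfrac12\sum_{v\ne1}\mu(v)\,\nabla f(v)^2.
\]
The difference $f(w)-f(1)$ is the sum of $\nabla f(v)$ over the elements $v\ne1$ in the chain of parents that starts at $w$.
By Cauchy-Schwarz its square is at most $3\sum_v(3/2)^{\ell(w)-\ell(v)}\nabla f(v)^2$.
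So for $f\in\cH_0$,
\[
\|f\|^2\le\|f-f(1)\|^2\le3\sum_{u\in W}\Bigl(\frac3{2q}\Bigr)^{\ell(u)}\cdot\sum_{v\ne1}\mu(v)\,\nabla f(v)^2.
\]
The first sum converges for all $q\ge2$.
\end{proof}

\begin{lem}\label{lem:gaparith}
The group $\Lambda=\bG(\cO_\cS)$ is a lattice in $L=\prod_{v\in\cS}\bG(K_v)$ with a gap in each factor.
\end{lem}
\begin{proof}
Since $\bG$ is simply connected, $L$ preserves types and acts strongly transitively.
That $\Lambda$ is a lattice is the theorem of Behr and Harder; see~\cite[I.3.2]{Mg}.
A factor of $X$ correspon to a non-compact factor $L_v=\bG(K_v)$.
Let $I'$ be the stabilizer of $c_0$ in the product of the other factors of $L$.
By strong approximation~\cite[II.6.8]{Mg} we have $L=\Lambda L_vI'$.
Hence $\Lambda\backslash L/I'=\Lambda_v\backslash L_v$, where $\Lambda_v$ is the projection of $\Lambda\cap L_vI'$.
This is a lattice in $L_v$.

Bekka and Lubotzky~\cite{BL} proved that, for any lattice $\Lambda_v$ in a simple algebraic group $L_v$ over a local field, the functions of mean zero in $L^2(\Lambda_v\backslash L_v)$ contain no almost invariant vectors.
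If~\eqref{eq:gap} failed, there would be unit vectors in $\cH_0$ that are almost invariant under the stabilizers in $L_v$ of the panels of $c_0$.
The union of these stabilizers is a compact generating set of $L_v$, which gives a contradiction.
\end{proof}

\subsection{Orbits of compact subgroups}
For the rest of the paper we assume that $\Lambda$ has a gap in each factor.
Let $M_wf(c)$ be the average of $f$ over the chambers $c'$ with $\delta(c,c')=w$.
Let $\hat h(c)$ be the gallery distance from $c$ to $\Lambda c_0$.

\begin{lem}\label{lem:decay}
There is $\varepsilon>0$ such that
\begin{itemize}
\item[\rm(a)] the norm of $M_w$ on $\cH_0$ is at most $Ce^{-\varepsilon\ell(w)}$;
\item[\rm(b)] the function $e^{\varepsilon\hat h}$ lies in $\cH$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The operators $M_w$ multiply along reduced words.
If $s$-panels have $q_s+1\ge3$ chambers, then $M_s=E_s-q_s^{-1}(1-E_s)$.
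Thus
\[
\|f\|^2-\|M_sf\|^2\ge\tfrac34\|f-E_sf\|^2,\qquad\|f-M_sf\|\le\tfrac32\|f-E_sf\|.
\]
Suppose that $f_j\in\cH_0$ are unit vectors with $\|M_wf_j\|\to1$.
Applying these inequalities one letter at a time gives $\|f_j-E_sf_j\|\to0$ for every letter $s$ of $w$.

Fix $l$ larger than the length of every element of a finite standard parabolic subgroup.
A reduced word of length $l$ involves all letters of some $S_i$.
So by~\eqref{eq:gap} each of the finitely many operators $M_w$ with $\ell(w)=l$ has norm less than $1$ on $\cH_0$.
This proves (a).

(b) Put $m_t=\mu(\hat h\ge t)$, and let $f$ be the indicator function of $\{\hat h\ge t+1\}$.
Then $f-E_sf$ is bounded by $1$ and is supported on $\{t\le\hat h\le t+1\}$.
Apply~\eqref{eq:gap} to $f-m_{t+1}$.
For large $t$ this gives $m_{t+2}\le m_{t+1}\le C(m_t-m_{t+2})$.
Hence $m_t$ decays exponentially.
\end{proof}

The next result says that a point far from $x\in O$ usually becomes low when it is moved by a random element fixing a few points near $x$.

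\begin{prop}\label{prop:moment}
There are $b>0$, $a_0$ and $C$ with the following property.
Let $x\in O$ and $r\ge1$.
Let $H$ be the pointwise stabilizer in $L$ of $x$ and of at most $d$ further points within distance $r$ of $x$.
If $\dist(x,p)\ge a_0r$, then
\[
\int_He^{2b\,h(kp)}\,dk\le C,
\]
where $dk$ is the Haar probability measure of $H$.
\end{prop}
\begin{proof}
Conjugating by an element of $\Lambda$, we may assume that $x=o$.
Balls in $X$ grow at most exponentially, so $[L_o:H]\le e^{Cr}$.
Also $|\Lambda\cap H|\le|\Lambda_o|$.
Therefore the image of $H$ in $\Lambda\backslash L$ has measure at least $e^{-Cr}$.

Let $c$ be a chamber containing $p$.
By thickness, the orbit $L_oc$ has at least $2^{\ell(\delta(c_0,c))}$ elements.
Hence the size $n$ of the orbit $Hc$ satisfies
\begin{equation}\label{eq:orbit}
\log n\ge\dist(o,p)/C-Cr.
\end{equation}

Let $\psi\in\cH_0$ be $e^{\varepsilon\hat h}$ minus its mean.
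For a chamber $c'$ define $\psi_{c'}\in L^2(\Lambda\backslash L)$ by $\psi_{c'}(\Lambda g)=\psi(gc')$.
The inner product of $\psi_{c'}$ and $\psi_{c''}$ depends only on $w=\delta(c',c'')$.
Taking $c'=c_0$ and averaging over $c''$, we see that it equals $\langle\psi,M_w\psi\rangle$.
So it is at most $Ce^{-\varepsilon\ell(w)}$ by Lemma~\ref{lem:decay}.

Put $\Psi=\frac1n\sum_{c'\in Hc}\psi_{c'}$.
At most $\sqrt n$ chambers lie within gallery distance $(\log n)/C$ of a given one.
It follows that $\|\Psi\|^2\le Cn^{-\varepsilon'}$ for a constant $\varepsilon'>0$.
On the image of $H$ in $\Lambda\backslash L$, the function $\Psi$ is constant, with value $\int_H\psi(kc)\,dk$.
Therefore
\[
\Bigl(\int_H\psi(kc)\,dk\Bigr)^2\le Ce^{Cr}n^{-\varepsilon'}.
\]
By~\eqref{eq:orbit} the right side is bounded if $a_0$ is large enough.
Finally $h(kp)\le C(1+\hat h(kc))$, so any sufficiently small $b$ works.
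\end{proof}

\section{Random fillings}\label{sec:random}

Let $Y$ be the full simplex on the set $O$.
The \emph{weight} of a simplex $\tau$ of $Y$ is $\wt(\tau)=e^{b\diam\tau}$, with $b$ as in Proposition~\ref{prop:moment}.
The weight of a chain $\sum c_\tau\tau$ is $\sum|c_\tau|\wt(\tau)$.
We use oriented chains, so a simplicial map kills the simplices on which it is not injective.
For $x\in X$ choose a nearest point $\pi(x)\in O$.
The restriction of $\pi$ to vertices defines a simplicial map $\pi\colon X\to Y$.

\subsection{The building at infinity}

\begin{lem}\label{lem:extension}
For $0\le k\le d-1$ there is a finite subdivision $D_k$ of the standard ordered $k$-simplex with the following properties.
Its facets are subdivided as $D_{k-1}$, and every simplicial map $\partial D_k\to\partial X$ extends to a simplicial map $D_k\to\partial X$.
The extension can be chosen to be a Borel function $\mathrm{ext}$ of the given map.
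\end{lem}
\begin{proof}
Let $k\ge1$ and suppose that $\partial D_k$ has been defined.
The image of a simplicial map $\partial D_k\to\partial X$ lies in boundedly many chambers.
Fix a chamber $\eta$ of $\partial X$, and let $B$ be the union of all minimal galleries from $\eta$ to these chambers.
Then $B$ has bounded size.
As in the proof of the Solomon-Tits theorem, ordering its chambers by their distance from $\eta$ is a shelling.
So $B$ is $(d-2)$-connected, and the map extends continuously to a map from the $k$-simplex to $B$.

Start with the cone over $\partial D_k$, and subdivide it barycentrically relative to the boundary.
After enough subdivisions there is a simplicial extension~\cite{Ze}, and this remains true after further subdivisions.
Up to isomorphism there are only finitely many possibilities for $B$ together with the map.
Hence a single subdivision $D_k$ serves for all of them.

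By (X2), restriction $\Hom(D_k,\partial X)\to\Hom(\partial D_k,\partial X)$ is now a continuous surjection between compact metrizable spaces of simplicial maps.
Such a surjection has a Borel section.
\end{proof}

\begin{defn}
Let $a\ge1$.
An \emph{$a$-labelled complex} is a finite simplicial complex $Z$ of dimension at most $d-1$, with a point $x_v\in O$ and a number $r_v\ge1$ for each vertex $v$.
We require that
\[
r_u\le ar_v,\qquad\dist(x_u,x_v)\le ar_v
\]
whenever $u$ and $v$ are adjacent.
For a simplex $\sigma$ put $r_\sigma=\min_{v\in\sigma}r_v$.
Let $Z_1$ be the subcomplex spanned by the vertices with $r_v=1$.
\end{defn}

\begin{prop}\label{prop:refine}
For each $a$ there is $C$ such that every $a$-labelled complex $Z$ has a subdivision $Z'$ and a random simplicial map $y\colon Z'\to Y$ with the following properties.
\begin{itemize}
\item[\rm(a)] The complex $Z_1$ is not subdivided, and $y(v)=x_v$ for its vertices.
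\item[\rm(b)] A $k$-simplex $\sigma$ of $Z$ is cut into at most $Cr_\sigma^k$ simplices of dimension $k$.
\item[\rm(c)] For every simplex $\tau$ of $Z'$ we have $\EE\wt(y(\tau))\le C$.
\end{itemize}
\end{prop}
\begin{proof}
Order the vertices of $Z$, and give each simplex the standard metric.

\emph{A random map to $\partial X$.}
For each simplex $\sigma$, with first vertex $v$, choose $g_\sigma$ at random from the stabilizer $L_{x_v}$, using Haar measure.
These choices are independent.
Subdivide the simplices as in Lemma~\ref{lem:extension}, and fix a vertex $\xi_0$ of $\partial X$.
Define $\xi\colon Z\to\partial X$ by induction on the skeleta:
\[
\xi(v)=g_v\xi_0,\qquad\xi|_\sigma=g_\sigma\,\mathrm{ext}(g_\sigma^{-1}\xi|_{\partial\sigma}).
\]
The map $\xi$ is $C$-Lipschitz on each simplex for the Tits angle.

Suppose that $g\in L$ fixes $x_v$ for all $v\in\sigma$.
Replace $g_\tau$ by $gg_\tau$ for all faces $\tau\subseteq\sigma$.
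This preserves the joint distribution of these elements, and replaces $\xi|_\sigma$ by $g\xi|_\sigma$.
So the distribution of $\xi|_\sigma$ is invariant under $g$.

\emph{A random map to $X$.}
Extend $v\mapsto x_v$ to a map $f\colon Z\to X$ by geodesic coning, and extend $v\mapsto r_v$ linearly to a function $r$.
Both maps are $Cr_\sigma$-Lipschitz on $\sigma$.
If $v\in\sigma$ has $r_v=r_\sigma$, then $f(\sigma)$ lies within distance $ar_\sigma$ of $x_v$, since balls are convex.
Put
\[
F(z)=[f(z),\ \xi(z),\ (a_0+1)a\,r(z)].
\]
By (X2), $F$ is $Cr_\sigma$-Lipschitz on $\sigma$.

For $z\in\sigma$ we have $\dist(x_v,F(z))\ge a_0ar_\sigma$.
The distribution of $F(z)$ is invariant under the pointwise stabilizer of $f(z)$ and the points $x_u$, $u\in\sigma$.
So Proposition~\ref{prop:moment} and Fubini's theorem give
\begin{equation}\label{eq:moment}
\EE\,e^{2b\,h(F(z))}\le C\qquad\text{for all }z\in Z.
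\end{equation}

\emph{The subdivision.}
In barycentric coordinates, the hyperplanes $t_i+\dots+t_j\in\frac1n\ZZ$ cut an ordered $k$-simplex into $n^k$ simplices of diameter at most $C/n$.
This is compatible with passing to faces.
Cut the interior of each simplex $\sigma$ of $Z$ in this way, taking for $n$ the least power $n_\sigma$ of $2$ that is at least $r_\sigma$.
For a face $\tau\subseteq\sigma$, the number $n_\tau$ is a multiple of $n_\sigma$ and is at most $2an_\sigma$.
So we obtain a decomposition into convex cells in which the boundary of each cell is a union of boundedly many cells.
Let $Z'$ be its barycentric subdivision relative to $Z_1$.
Then (b) holds, and $F$ maps each simplex of $Z'$ to a set of bounded diameter.

For a vertex $z$ of $Z'$, put $y(z)=x_z$ if $z\in Z_1$ and $y(z)=\pi(F(z))$ otherwise.
Then (a) holds, and
\[
\diam y(\tau)\le C+2\max_z h(F(z)),
\]
where $z$ runs over the vertices of $\tau$.
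Now (c) follows from~\eqref{eq:moment}.
\end{proof}

\subsection{Moving a filling}

\begin{prop}\label{prop:push}
For every $R$ there is $C$ with the following properties.
\begin{itemize}
\item[\rm(a)] Let $1\le k\le d-1$, and let $c$ be a $k$-chain of $X$ with boundary in $X(R)$.
Then there is a $k$-chain $c'$ of $Y$ with $\partial c'=\pi\partial c$ and $\wt(c')\le C\|c\|$.
\item[\rm(b)] Let $d\ge3$, and let $\omega$ be a closed edge path in $X(R)$ that decomposes into the boundaries of $n$ triangles of $X$.
Then $\pi\omega$ decomposes into the boundaries of triangles of $Y$ whose total weight is at most $Cn$.
\end{itemize}
\end{prop}
\begin{proof}
We first round the vertices of $X$ to a labelled complex whose scale is the height.
Fix an integer $j_0\ge1$ with $2^{j_0}>R$.
Call a vertex $x$ \emph{low} if $h(x)<2^{j_0}$, and \emph{high} otherwise.

For each $j\ge j_0$ take the cover of (X3) with $r=2^j$, and intersect its members with $\{2^j\le h<2^{j+1}\}$.
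For each non-empty set $B$ obtained in this way, put $r_B=2^j$ and choose $x_B\in\pi(B)$.
Define
\[
\phi_B(x)=\max\bigl(0,\ 1-4\dist(x,B)/r_B\bigr).
\]
The \emph{candidates} of a high vertex $x$ are the sets $B$ with $\phi_B(x)>0$.
The only candidate of a low vertex $v$ is $v$ itself, with the labels $r_v=1$ and $x_v=\pi(v)$.

If $v$ is a candidate of $x$, then $r_v$ lies within a constant factor of $1+h(x)$, and $\dist(x,x_v)\le Cr_v$.
By (X3), each vertex has boundedly many candidates.
Consider the finitely many simplices involved in $c$, or in $\omega$ and its decomposition, together with their faces.
Let $Z$ consist of all sets obtained from one of these by replacing each vertex by a candidate.
Then $Z$ is $a$-labelled, for a constant $a$ that is independent of $c$ and $\omega$.

Choose independent numbers $t_B$ uniformly from $[1,2]$.
For low $x$ put $\rho(x)=x$.
For high $x$ let $\rho(x)$ be the set $B$ that maximizes $t_B\phi_B(x)$.
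Then $\rho$ is a random simplicial map to $Z$.
The maximum is at least $1$, so $\phi_{\rho(x)}(x)\ge\frac12$.

Let $\tau=\{z_0,\dots,z_k\}$ be one of our simplices and put $r=1+h(z_0)$.
We claim that
\begin{equation}\label{eq:round}
\Pr(\rho\text{ is injective on }\tau)\le Cr^{-k}.
\end{equation}
If $\tau$ has a low vertex, then $r$ is bounded and there is nothing to prove.
Otherwise $\max_Bt_B\phi_B$ varies by at most $C/r$ on the vertices of $\tau$.
Fix distinct candidates $B_0,\dots,B_k$.
If $\rho(z_i)=B_i$ for all $i$, then
\[
|t_{B_i}\phi_{B_i}(z_i)-t_{B_0}\phi_{B_0}(z_0)|\le C/r,\qquad\phi_{B_i}(z_i)\ge\tfrac12.
\]
Given $t_{B_0}$, this confines each of $t_{B_1},\dots,t_{B_k}$ to an interval of length $C/r$.
Summing over the boundedly many choices of candidates proves~\eqref{eq:round}.

Now take $Z'$ and $y$ from Proposition~\ref{prop:refine}, with $y$ independent of $\rho$.
Apply $\rho$ to $\tau$, subdivide, and apply $y$.
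The result is zero unless $\rho$ is injective on $\tau$.
So its expected weight is at most $Cr^{-k}\cdot Cr^k\le C$.
These three operations compose to a chain map that agrees with $\pi$ on $X(R)$.
Hence the image $c'$ of $c$ has boundary $\pi\partial c$ and expected weight at most $C\|c\|$.
Some outcome then satisfies (a).

The same operations send edges to paths, and they send $\omega$ to $\pi\omega$.
If $\rho$ is not injective on a triangle, then the boundary of that triangle goes to a path made of returns.
Otherwise it goes to a path that decomposes into the images of the boundaries of the triangles of the subdivision.
Thus the same estimate with $k=2$ proves (b).
\end{proof}

\section{Fillings of bounded height}\label{sec:final}

A chain of polynomial weight in $Y$ has only simplices of logarithmic diameter.
This allows an induction on the diameter.

Call a chain map $\Omega$ from $Y$ to $X$, defined in degrees at most $k$, \emph{tame} if it has the following three properties.
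It is the identity on $O$, it takes values in some $X(R_k)$, and $\|\Omega\sigma\|$ is bounded by a polynomial in $\diam\sigma$.

\begin{lem}\label{lem:homotopy}
Let $\Omega$ be tame in degrees at most $k-1$.
For every $R$ there are $R'$ and a homomorphism $D$, from chains of $X(R)$ of dimension at most $k-1$ to chains of $X(R')$, such that
\[
\partial D+D\partial=1-\Omega\pi,\qquad\|Dz\|\le C\|z\|.
\]
\end{lem}
\begin{proof}
For a vertex $x$, let $Dx$ be a shortest edge path from $\pi(x)$ to $x$.
For a simplex $\tau$ of positive dimension we have $\diam\pi(\tau)\le2R+1$.
So, by induction, the cycle $\tau-\Omega\pi\tau-D\partial\tau$ has bounded norm and bounded height.
Let $D\tau$ be the filling given by (X1).
\end{proof}

\begin{lem}\label{lem:tame}
There is a tame chain map in degrees at most $d-1$.
\end{lem}
\begin{proof}
Suppose that $\Omega$ is tame in degrees at most $k-1$, where $1\le k\le d-1$.
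Take $D$ from Lemma~\ref{lem:homotopy} with $R=R_{k-1}$.
Let $\sigma$ be a $k$-simplex of $Y$ of diameter $t$, and put $z=\Omega\partial\sigma$.
Then $z$ bounds a chain $c$ of $X$ whose norm and height are bounded by a polynomial in $t$.
For $k=1$ this is a shortest edge path, and for $k\ge2$ it is given by (X1).

Proposition~\ref{prop:push}(a) gives a chain $c'$ with $\partial c'=\pi z$ and $\wt(c')\le(2+t)^C$.
All simplices of $c'$ have diameter at most $C\log(2+t)$.
This is at most $t/2$ when $t$ exceeds a constant $t_0$.
So we may define recursively
\[
\Omega\sigma=\begin{cases}c&\text{if }t\le t_0,\\ \Omega c'+Dz&\text{if }t>t_0.\end{cases}
\]
In the second case the boundary is $\Omega\pi z+(z-\Omega\pi z)=z$, as required.

Each value of $\Omega$ is a sum of chains $Dz$ and of chains $c$ with $t\le t_0$.
Hence all values lie in a single complex $X(R_k)$.
The function $f(t)=1+\sup\{\|\Omega\sigma\|\mid\diam\sigma\le t\}$ is finite and satisfies the hypothesis of Lemma~\ref{lem:boot}.
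So it is bounded by a polynomial.
\end{proof}

\begin{thm}\label{thm:lattice}
A lattice $\Lambda$ with a gap in each factor is undistorted up to dimension $d-1$.
If $d\ge3$, then $\Lambda$ is finitely presented and its Dehn function is quadratic.
\end{thm}
\begin{proof}
Let $c$ be a $k$-chain with boundary in $X(R)$, where $1\le k\le d-1$.
Take $c'$, $D$ and $\Omega$ from Proposition~\ref{prop:push}(a) and Lemmas~\ref{lem:homotopy} and~\ref{lem:tame}.
The chain $\Omega c'+D\partial c$ has boundary $\partial c$ and bounded height.
Any polynomial in $t\ge0$ is at most $Ce^{bt}$, so $\|\Omega c'\|\le C\wt(c')\le C\|c\|$.
Also $\|D\partial c\|\le C\|c\|$.
This proves the first statement.

Now let $d\ge3$.
By the case $k=1$, any two points $x,x'\in O$ are joined by a path of bounded height and of length at most $C\dist(x,x')$.
Since the action is proper, $\Lambda$ is finitely generated, and $\gamma\in\Lambda$ has word length at most $C(1+\dist(o,\gamma o))$.
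Lift each point of $O$ to $\Lambda$, and each edge of $Y$ to a shortest path in the Cayley graph.
The boundary of a triangle $\tau$ of $Y$ then lifts to a relation of length at most $C(1+\diam\tau)$.

Take a relation of length $n\ge2$.
Map its vertices to $O$ and join them by shortest edge paths.
We get a closed path $\omega$ of length at most $Cn$ in a fixed complex $X(R)$.
The lift of $\pi\omega$ differs from the given relation by $O(n)$ relations of bounded length.
By (X1) and Proposition~\ref{prop:push}(b), the given relation therefore decomposes into relations of lengths $n_1,n_2,\dots$ with
\begin{equation}\label{eq:sum}
\sum_ie^{b'n_i}\le Cn^2,
\end{equation}
for a constant $b'>0$.

In particular $n_i\le C\log n$, which is less than $n$ for large $n$.
So $\Lambda$ is finitely presented, and $\Dehn(n)\le Cn^2\Dehn(C\log n)$.
By Lemma~\ref{lem:boot} the Dehn function is bounded by a polynomial, and hence by $Ce^{b'n}$.
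Using~\eqref{eq:sum} once more, we find that the given relation has area at most
\[
\sum_i\Dehn(n_i)\le C\sum_ie^{b'n_i}\le Cn^2.
\]

For the lower bound it suffices to show that $\Lambda$ is not hyperbolic.
If $\Lambda$ is cocompact, then it is quasi-isometric to $X$, which contains a Euclidean plane.
Otherwise the sum of $1/|\Lambda_c|$ over the infinitely many orbits of chambers converges.
So $\Lambda$ has finite subgroups of arbitrarily large order, which a hyperbolic group does not have.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:arith}.}
Combine Lemma~\ref{lem:gaparith} with Theorem~\ref{thm:lattice}.
\qed

\paragraph{Proof of Theorem~\ref{thm:KM}.}
If $W$ is affine, then $|S|\ge3$ because $A$ is $2$-spherical.
So $\Delta_+\times\Delta_-$ has dimension $2(|S|-1)\ge4$, and part (a) follows from Lemma~\ref{lem:gapKM} and Theorem~\ref{thm:lattice}.
Part (b) follows from (K5) and Propositions~\ref{prop:lower} and~\ref{prop:upper}.
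\qed

\end{document}
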